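# The capacity regions of quantum multiple access channels are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yard, Devetak and Hayden expressed the capacity regions of a two-sender quantum multiple access channel as unions over all block lengths. We determine the exact algorithmic strength of these formulas. Approximating the regions, even within an arbitrarily large additive constant, is as hard as the halting problem, and the formulas supply the matching upper bound. Hence the regularization cannot be removed, cannot be truncated at a computable block length, and cannot be matched by computable outer bounds. The channels are finite-dimensional, memoryless and unassisted.

## 1. Background and results

Let $\mathcal N:AB\to C$ be a channel with senders Alice ($A$) and Bob ($B$). Write $I_c(R\rangle C)=H(C)-H(RC)$, and let $R_A,R_B$ purify independent inputs to $\mathcal N^{\otimes n}$. Yard, Devetak and Hayden [1] proved the following; for the second item see also [2].

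- The classical–quantum region $\mathcal{CQ}(\mathcal N)$ is the closure of the nonnegative pairs satisfying $nR\le I(X;C^n)$ and $nQ\le I_c(R_B\rangle C^nX)$, for some $n$ and some inputs. Here $X$ labels an ensemble of pure inputs for Alice.
- The quantum–quantum region $\mathcal Q(\mathcal N)$ is the closure of the nonnegative pairs satisfying, for some $n$ and some inputs,
$$nQ_a\le I_c(R_A\rangle R_BC^n),\quad nQ_b\le I_c(R_B\rangle R_AC^n),\quad n(Q_a+Q_b)\le I_c(R_AR_B\rangle C^n).$$

Both regions are sections of their four-dimensional region $\mathcal S(\mathcal N)$.

Let $Q_\Sigma$ be the largest quantum sum rate. Let $Q_B$ be Bob's largest quantum rate, which is the same in all three regions. Let $F_n$ be the maximum of $I_c(R_AR_B\rangle C^n)$ over product inputs $\rho^{A^n}\otimes\sigma^{B^n}$, and let $F_n^0$ be the maximum with $\rho$ pure. Then
$$Q_\Sigma=\sup_n F_n/n,\qquad Q_B=\sup_n F_n^0/n. \tag{1}$$
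For the first formula, note that at a maximizer both individual bounds are nonnegative. For example, $I_c(R_A\rangle R_BC^n)=F_n-I_c(R_B\rangle C^n)\ge F_n-F_n^0$ by convexity. The two bounds add up to at least $F_n$ by strong subadditivity. Both suprema in (1) are limits, by superadditivity.

### Best previous results

The authors of [1] removed the regularization for particular channels. In general, one letter is not enough [3], and Cubitt et al. [4] showed that no fixed number of letters is enough. These results leave open a block length bounded in terms of the dimensions, or a different, computable formula.

Leditzky, Alhejji, Levin and Smith [5] proved NP-hardness for unassisted classical multiple access channels. They also proved that exact membership is undecidable for an achievable region in which the senders *share entanglement*.

Bhattacharyya, Mehta and Zhao [6] proved that estimating the quantum capacity of a channel given by a circuit is QMA-hard, and conjectured that it is RE-complete. They proved undecidability for a restricted, entanglement-assisted, one-shot zero-error capacity.

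Undecidability is also known for channels with memory [7] and for exact solvability of network coding problems [8]. To my knowledge, it was open whether the regions of [1] are computable.

### New results

**Theorem 1.** Let $\operatorname{cap}$ be any one of the following:

- **(a)** $Q_\Sigma$, even for channels that are convex combinations of products $\mathcal N_A\otimes\mathcal N_B$;
- **(b)** $Q_B$;
- **(c)** the largest *classical* rate of the third sender of a three-sender quantum multiple access channel.

There is an algorithm that, given a Turing machine $\mathfrak M$ and an integer $\gamma\ge1$, outputs a rational $r$ and a finite-dimensional channel $\mathcal N$ with rational Choi matrix such that
$$\mathfrak M\text{ halts}\ \Rightarrow\ \operatorname{cap}(\mathcal N)\ge r+\gamma,\qquad \mathfrak M\text{ does not halt}\ \Rightarrow\ \operatorname{cap}(\mathcal N)\le r.$$

**Corollary 2.**

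1. Deciding whether $Q_\Sigma\ge r+1$ or $Q_\Sigma\le r$ is RE-complete. The same holds for $Q_B$.
2. No algorithm approximates $\mathcal{CQ}$, $\mathcal Q$ or $\mathcal S$ within any fixed Hausdorff distance.
3. There is no computable $n(\mathcal N)$ such that block lengths up to $n(\mathcal N)$ always give $\mathcal{CQ}$, or always give $\mathcal Q$, within distance 1.
4. Suppose an algorithm lists valid rational upper bounds on $Q_\Sigma$ (or on $Q_B$). For every $\gamma$, there is a channel on which every listed bound is too large by at least $\gamma$.

Item 1 is the two-sender analogue of the conjecture in [6], with the threshold as part of the input. The single-sender conjecture is not settled here.

The idea is to make the *block length* play the role of the *dimension of an entangled strategy* for a nonlocal game. The channel adds weakly correlated noise to the two inputs. Each sender can reveal a subspace of the noise in a block to the receiver and hide the rest. The rate then depends on the relative position of the two subspaces. The main work is a converse, uniform in the block length, showing that no other quantum inputs do appreciably better.

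## 2. Tools

Logarithms are natural; the unit does not affect Theorem 1. We use the standard entropy inequalities, also for finite-dimensional systems correlated with continuous classical variables. We also use the following results.

**(T1) MIP\*=RE [9].** From $\mathfrak M$ one can compute a finite two-player game with these properties. If $\mathfrak M$ halts, the game has a perfect strategy using projective measurements on a finite-dimensional maximally entangled state. Otherwise, every finite-dimensional strategy wins with probability at most $1/2$. (The perfect strategy of [9] is projective and consistent. Its projections therefore commute with the reduced states, and restricting to an eigenspace makes the state maximally entangled.)

**(T2) Continuity [10].** Suppose two channels with output $C$ are within diamond distance $\eta\le1/2$. On any common input, with or without a reference, the output entropies of their $n$-th powers differ by at most $n(4\eta\log|C|+2H_2(\eta))$, where $H_2$ is the binary entropy.

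**(T3) Gaussian contraction.** Let $G,G'$ be jointly Gaussian standard vectors whose cross-covariance has norm at most $\varepsilon$.

- (i) Hermite components of different degrees in $G$ and $G'$ are orthogonal. If $\phi,\phi'$ have only degrees $\ge2$, then $|\mathbb E\,\phi(G)\phi'(G')|\le\varepsilon^2\|\phi\|_{L^2}\|\phi'\|_{L^2}$ [11].
- (ii) If $G'=\varepsilon G+\sqrt{1-\varepsilon^2}\,\xi$, with $\xi$ standard Gaussian and independent of $(G,T)$, then $I(T;G')\le\varepsilon^2I(T;G)$. This is the entropy decay given by Gross's logarithmic Sobolev inequality [12].

**(T4) Gibbs variational inequality.** $D(\mu\|\nu)\ge\mathbb E_\mu\phi-\log\mathbb E_\nu e^\phi$.

## 3. An undecidable problem about two subspaces

For operators on $\mathbb R^n$ or $\mathbb R^k\otimes\mathbb R^n$, put $\tau=\frac1n\operatorname{Tr}$ and $\|X\|_2^2=\tau(X^TX)$. A $k\times k$ matrix acts on the first factor. Projections are orthogonal.

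An *instance* is a triple of rational symmetric $k\times k$ matrices with $\frac12\le K\le2$ and $L_A,L_B\ge0$. Define
$$v_n=\max\{\tau(P_AL_A)+\tau(P_BL_B):\ P_AKP_B=0\},\qquad v=\sup_nv_n,$$
where $P_A,P_B$ range over projections on $\mathbb R^k\otimes\mathbb R^n$.

Write $P'$ for the projection onto $K(\operatorname{ran}P)$. The constraint says $P_B\le1-P_A'$, so
$$v_n=\max_P\ \tau(PL_A)+\tau((1-P')L_B). \tag{2}$$

**Lemma 3.** If $0\le J_A,J_B\le1$, then
$$\tau(J_AL_A)+\tau(J_BL_B)\le v_n+4\|L_B\|_2\,\tau(J_AKJ_BK)^{1/2}.$$

*Proof.* First let $J_A=P$ and $J_B=\Pi$ be projections, and put $c=\tau(PK\Pi K)$. The nonzero eigenvalues of $KPK$ are at least $1/4$, so $P'\le4KPK$. Thus $\|P'\Pi\|_2^2\le4c$, and
$$\|\Pi-(1-P')\Pi(1-P')\|_2\le4\sqrt c.$$
Since $(1-P')\Pi(1-P')\le1-P'$, the claim follows from (2).

In general, write each $J$ as $\int_0^1\mathbf 1_{J>t}\,dt$, average over the two parameters independently, and use concavity of the square root. ∎

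**Lemma 4.** From $\mathfrak M$ one can compute an instance and rationals $v_-<v_+$ such that $v\ge v_+$ if $\mathfrak M$ halts, and $v\le v_-$ otherwise.

*Proof. Step 1: from games to graphs.* We use the game graph of Mančinska, Roberson and Varvitsiotis [13]; see [14] for a sharper robust analysis.

Take the game of (T1), make the players' question sets disjoint, and let $q$ be the total number of questions. The vertices are the $k$ question–answer pairs $(x,a)$. Join different answers to the same question. Also join $(x,a)$ and $(y,b)$ if $(x,y)$ is asked with positive probability and $(a,b)$ loses.

Let $W$ be the adjacency matrix and put
$$\beta(P)=\tau(P)-2\tau(PWPW).$$
Let $\beta_*$ be the supremum of $\beta(P)$ over all $n$ and all block-diagonal projections $P=\bigoplus P_{xa}$.

For such a $P$, put $M_x=\sum_aP_{xa}$. We have
$$\tau(M_x)-\sum_{a\ne a'}\tau(P_{xa}P_{xa'})=1-\|1-M_x\|_2^2.$$
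It follows that
$$\Delta:=q-\beta(P)\ \ge\ \sum_x\|1-M_x\|_2^2+4\sum_{\text{losing edges}}\tau(P_{xa}P_{yb}). \tag{3}$$

If $\mathfrak M$ halts, the perfect strategy gives $\beta_*=q$. Here we transpose the second player's projections and regard complex matrices as real matrices of twice the size.

Suppose $\mathfrak M$ does not halt and $\Delta\le1$. Put $\Theta_x=\max(M_x,1)^{-1/2}$ and $\tilde P_{xa}=\Theta_xP_{xa}\Theta_x$. Then $\sum_a\tilde P_{xa}\le1$. Since $0\le1-\Theta_x\le|1-M_x|$, we also have $\|\tilde P_{xa}-P_{xa}\|_2\le2\sqrt\Delta$.

For every pair $(x,y)$ that is asked, (3) gives
$$\sum_{(a,b)\text{ winning}}\tau(P_{xa}P_{yb})\ge\tau(M_xM_y)-\Delta\ge1-4\sqrt\Delta.$$
Complete the $\tilde P_{xa}$ to measurements and use a maximally entangled state. This strategy wins with probability at least $1-8k^2\sqrt\Delta$. By (T1), $\beta_*\le q-\delta$, where $\delta=(16k^2)^{-2}$.

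*Step 2: from graphs to instances.* Put $\Lambda=\operatorname{diag}(1,\dots,k)$ and $Y_\pm=s\Lambda\pm W$. Define
$$K=1+tY_+,\qquad L_B=Y_-+(sk+k+1)1,\qquad L_A=L_B+t(1-2W^2).$$
For a positive integer $s$ and a small rational $t>0$, this is an instance.

If $Z$ is an isometry onto $\operatorname{ran}P$, then $P'=KZ(Z^TK^2Z)^{-1}Z^TK$. The Neumann series gives
$$P'=P+t\big[(1-P)Y_+P+PY_+(1-P)\big]+O(t^2)$$
in operator norm. The constant is computable from $s,k$ and does not depend on $n$ or $P$. Moreover,
$$2\tau((1-P)Y_+PY_-)=\tau([P,Y_+]^T[P,Y_-])=s^2\|[P,\Lambda]\|_2^2-\|[P,W]\|_2^2,$$
and $\|[P,W]\|_2^2=2\tau(PW^2)-2\tau(PWPW)$. The objective in (2) therefore equals
$$\operatorname{Tr}_{\mathbb R^k}L_B+t\big(\beta(P)-s^2\|[P,\Lambda]\|_2^2\big)+O(t^2).$$

Let $P_d$ be the block-diagonal part of $P$. Then $\|P-P_d\|_2\le z:=\|[P,\Lambda]\|_2$. On block-diagonal matrices, $\beta$ is affine in each block because $W$ has zero diagonal. Hence $\beta(P_d)\le\beta_*$. Since $\|W\|\le k$,
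$$\beta(P)-s^2z^2\le\beta_*+4k^{5/2}z-s^2z^2\le\beta_*+4k^5/s^2.$$
Block-diagonal projections have $z=0$. Choosing $s$ large and then $t$ small thus ensures
$$\big|(v-\operatorname{Tr}_{\mathbb R^k}L_B)/t-\beta_*\big|\le\delta/3.$$
Together with Step 1, this proves the lemma. ∎

## 4. The channel

Fix an instance and an integer $m\ge4$. **In Sections 4–6, all constants in $O(\cdot)$ are computable from the instance alone.** They do not depend on $n$, on the inputs, or on the parameters $m,\kappa,h$.

### The noise

Let $G_A,G_B$ be jointly Gaussian standard vectors in $\mathbb R^k$ with $\mathbb E\,G_AG_B^T=K/m$. Put $\ell=\max(\|L_A\|,\|L_B\|)$. Choose a rational $\kappa>0$ with
$$\kappa\le m^{-2},\qquad \big((1+\kappa m)^{mk}-1\big)\,e^{2m^2k^2\ell}\le1. \tag{4}$$

We describe Alice's side. Bob's side is defined in the same way from $G_B$ and $L_B$, with independent auxiliary randomness.

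Put $f(g)=m\sin(L_A^{1/2}g/m)$, coordinatewise. A *flag* is a vector in $\{\pm1\}^k$ whose coordinates, given $G_A$, are independent with mean vector $\kappa f(G_A)$. Generate $m$ conditionally independent flags $\mathbf S_A=(S_A^1,\dots,S_A^m)$, and write $S_A=S_A^m$.

Let $[\cdot]$ denote coordinatewise rounding to the nearest point of $h^{-2}\mathbb Z$, with ties rounded up. Let $\mathbb G$ be the finite group $(h^{-2}\mathbb Z/h^3\mathbb Z)^k$. The *shift* $N_A\in\mathbb G$ is the class of $[G_A+\xi/h]$, where $\xi$ is an independent standard Gaussian vector.

Choose an integer $h\ge m/\kappa$ such that
$$I(G_A;G_B)-I(N_A;N_B)<\kappa^2/m. \tag{5}$$
Such an $h$ exists: the centered representatives of $(N_A,N_B)$ converge in probability to $(G_A,G_B)$, and mutual information is lower semicontinuous. It can be found by search, since the quantities in (5) are computable from Gaussian integrals.

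### The action on the inputs

Alice's input space is $\mathbb C^{\mathbb G}$. Let $p(a,s)$ be the law of $(N_A,\mathbf S_A)$. The channel $\mathcal N$ samples $(N_A,\mathbf S_A,N_B,\mathbf S_B)$ and acts on Alice's side as follows.

1. Apply the isometry $|x\rangle\mapsto\sum_{a',s'}\sqrt{p(a',s')}\,|x,a',s'\rangle\otimes|x+a',s'\rangle$ and discard the second tensor factor.
2. Add $N_A$ to the register containing $x$.
3. Append the flags $S_A^1,\dots,S_A^{m-1}$. The last flag $S_A$ is withheld.

It acts likewise on Bob's side and gives both results to the receiver. Thus $\mathcal N$ is a finite convex combination of product channels, with computable weights and computable real Choi matrices.

Define the computable single-letter constant
$$\Gamma_0=I(S_A;G_A)+I(S_B;G_B)-I(G_A;G_B).$$

**Proposition 5.** For every $n\ge1$,
$$\frac{F_n(\mathcal N)}n=-\Gamma_0+\frac{\kappa^2}2\big(v_n+O(m^{-1/2})\big).$$

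The proof occupies the rest of this section and Sections 5 and 6. From now on the noise variables denote $n$ independent copies, so $G_A\in\mathbb R^k\otimes\mathbb R^n$.

### An exact formula for the coherent information

Fix a product input. Let $U,V$ be the two sides of the output, and put $\bar U=R_AU$ and $\bar V=R_BV$. Given $(G_A,G_B)$, the systems $\bar U,S_A,\bar V,S_B$ are independent. The first two depend only on $G_A$, and the last two only on $G_B$. Put
$$\Gamma(U,V)=I(S_A;U)+I(S_B;V)-I(U;V).$$

With the last flag restored, one use of Alice's marginal channel has the dilation
$$|x\rangle\mapsto\sum_{a,s,a',s'}\sqrt{p(a,s)p(a',s')}\;|x+a,a',s',s\rangle\otimes|x+a',a,s,s'\rangle.$$
This is invariant under exchanging output and environment, as for the symmetric channels of [15]. Hence $H(US_A)=H(\bar US_A)$, or equivalently
$$H(U)-H(\bar U)=I(S_A;U)-I(S_A;\bar U).$$
The same holds for Bob. Therefore
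$$I_c(R_AR_B\rangle UV)=\Gamma(U,V)-\Gamma(\bar U,\bar V). \tag{6}$$

### Two properties of the flags

A sign with mean $z$ has relative entropy at most $z^2$ from a uniform sign. Hence
$$I(S_A;G_A)\le\kappa^2\,\mathbb E|f(G_A)|^2=O(n\kappa^2). \tag{7}$$
In particular, adjoining a fresh flag $S$ to one argument of a mutual information increases it by at most $H(S)-H(S|G_A)=O(n\kappa^2)$.

**Lemma 6.** There is a stochastic map of $G_B$ whose output has the same conditional law given $G_A$ as $\mathbf S_A$. The same holds with $A$ and $B$ exchanged.

*Proof.* It suffices to treat one channel use. Write
$$\Pr(\mathbf S_A=s\mid G_A=g)=2^{-mk}(1+t_s(g)).$$
Each $t_s$ is a real trigonometric polynomial, and $\sum_st_s=0$. Its frequencies satisfy $|\omega|\le k\sqrt\ell$. The absolute values of its coefficients sum to at most $(1+\kappa m)^{mk}-1$.

Given $G_A$, the vector $G_B$ is Gaussian with mean $KG_A/m$ and covariance at most $1$. For $\omega'=mK^{-1}\omega$, this gives
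$$\mathbb E[e^{i\omega'\cdot G_B}\mid G_A]=c_\omega e^{i\omega\cdot G_A},\qquad c_\omega=c_{-\omega}\ge e^{-2m^2k^2\ell}.$$
Replace each $e^{i\omega\cdot g}$ in $t_s$ by $c_\omega^{-1}e^{i\omega'\cdot g}$, and call the result $t_s'$. The $t_s'$ are real and sum to zero, and $|t_s'|\le1$ by (4). So $2^{-mk}(1+t_s'(G_B))$ is the required stochastic map. ∎

## 5. The upper bound in Proposition 5

We bound the two terms of (6) separately, for an arbitrary product input.

**Lemma 7.** $\Gamma(\bar U,\bar V)\ge n\Gamma_0-O(n\kappa^2/m)$.

*Proof.* Let $\bar U_0$ be $\bar U$ without the flags appended in step 3. Put $\bar U_j=\bar U_0S_A^1\cdots S_A^j$, so that $\bar U=\bar U_{m-1}$. Define $\bar V_l$ likewise. Put
$$a_j=I(G_A;\bar U_j),\qquad b_l=I(G_B;\bar V_l),\qquad \iota_*=a_m+b_m-I(G_A;G_B),$$
$$\iota(j,l)=I(G_AG_B;\bar U_j\bar V_l)=a_j+b_l-I(\bar U_j;\bar V_l).$$
The last equality follows from conditional independence. So does $I(S_A;\bar U)=I(S_A;G_A)-(a_m-a_{m-1})$. Consequently
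$$\Gamma(\bar U,\bar V)=n\Gamma_0+\iota(m-1,m-1)-\iota_*. \tag{8}$$

Data processing and Lemma 6 give
$$I(\bar U_0;\bar V_m)\le I(\bar U_0;G_B)=I(G_A;G_B)-I(G_A;G_B|\bar U_0)\le I(G_A;G_B)-(a_m-a_0).$$
Thus $\iota(0,m)\ge\iota_*$, and (7) gives $\iota(0,m-1)\ge\iota_*-O(n\kappa^2)$. Symmetrically, $\iota(m,m-1)\ge\iota(m,0)\ge\iota_*$.

The increments
$$\iota(j+1,l)-\iota(j,l)=H(S_A^{j+1}|\bar U_j\bar V_l)-H(S_A|G_A)$$
are nonincreasing in $j$, by strong subadditivity and exchangeability of the flags. So $\iota$ is concave in $j$, and
$$\iota(m-1,m-1)\ge\Big(1-\frac1m\Big)\iota(m,m-1)+\frac1m\,\iota(0,m-1)\ge\iota_*-O(n\kappa^2/m).$$
Substitute this into (8). ∎

**Lemma 8.** $\Gamma(U,V)\le\frac{n\kappa^2}2\big(v_n+O(m^{-1/2})\big)$.

*Proof. Step 1: extracting matrices.* Let $Z_A$ consist of $U$ and one fresh flag, conditionally independent of everything else given $G_A$. Let $\rho_g$ be the state of $Z_A$ given $G_A=g$. Let $\mu$ be the law of $G_A$, put $\rho=\int\rho_g\,d\mu$, and work on the support of $\rho$. Define
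$$\mathcal L_\rho(X)=\int_0^\infty(\rho+t)^{-1}X(\rho+t)^{-1}\,dt.$$
This map is positive and self-adjoint, and $\mathcal L_\rho(\rho)=1$. So $\mathcal L_\rho(\rho_g)\,\mu(dg)$ is a measurement, of the kind introduced by Beigi and Tomamichel [16]. Call its outcome $\hat G_A$.

The pair $(G_A,\hat G_A)$ has the symmetric density $\operatorname{Tr}\rho_g\mathcal L_\rho(\rho_{g'})$ with respect to $\mu\otimes\mu$. In particular, $\hat G_A$ is standard Gaussian.

For real $\phi\in L^2(\mu)$, put $\rho[\phi]=\int\phi(g)\rho_g\,d\mu$ and
$$\|\phi\|_\rho^2:=\operatorname{Tr}\rho[\phi]\,\mathcal L_\rho(\rho[\phi])=\mathbb E\,\phi(G_A)\phi(\hat G_A).$$
The trace is nonnegative, and the expectation is at most $\|\phi\|_{L^2}^2$ by Cauchy–Schwarz. So $\|\cdot\|_\rho$ is a seminorm dominated by the $L^2$ norm. Taking $\phi$ linear shows that
$$J_A:=\mathbb E\,\hat G_AG_A^T\quad\text{satisfies}\quad0\le J_A\le1.$$
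Define $Z_B,\hat G_B,J_B$ in the same way.

*Step 2: the terms $I(S_A;U)$ and $I(S_B;V)$.* Let $u$ index the $kn$ coordinates of $S_A$. By the chain rule,
$$I(S_A;U)\le\sum_uI(S_{A,u};US_{A,<u})\le\sum_uI(S_{A,u};Z_A).$$
The second inequality holds because coordinates of the fresh flag can replace $S_{A,<u}$ without changing the joint state.

Each $S_{A,u}$ is uniform, since $f$ is odd. Its two values give $Z_A$ the states $\rho+X$ with $X=\pm\kappa\rho[f_u]$. Here $\operatorname{Tr}X=0$, and $X\ge-\rho/m$ because $|\kappa f_u|\le1/m$. Taylor's formula gives
$$D(\rho+X\|\rho)=\int_0^1(1-t)\operatorname{Tr}X\mathcal L_{\rho+tX}(X)\,dt\le\frac{\kappa^2\|f_u\|_\rho^2}{2(1-1/m)}.$$
We used that $\operatorname{Tr}X\mathcal L_\sigma(X)$ is decreasing in $\sigma$ and homogeneous of degree $-1$ in $\sigma$. Both facts follow from the integral defining $\mathcal L_\sigma$.

Since $|\sin z-z|\le|z|^3/6$, the function $f_u$ is within $O(m^{-2})$ in $L^2$ of the linear function $(L_A^{1/2}g)_u$. The squared seminorms of these linear functions sum to $\operatorname{Tr}J_AL_A$. Hence
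$$I(S_A;U)\le\frac{n\kappa^2}2\big(\tau(J_AL_A)+O(1/m)\big). \tag{9}$$
The same holds for Bob.

*Step 3: the constraint.* Put $c=\tau(J_AKJ_BK)$. The function $\mathbb E[\hat G_A|G_A]$ has mean zero, linear Hermite part $J_AG_A$, and squared $L^2$ norm at most $kn$. The same holds for Bob. Conditional independence and (T3)(i), with $\varepsilon=2/m$, give
$$\mathbb E\,\hat G_A^TK\hat G_B=nc/m+O(n/m^2).$$

Apply (T4) with $\phi=m^{-2}\hat G_A^TK\hat G_B$, taking $\nu$ to be the product of the two standard Gaussian marginals. Then
$$\log\mathbb E_\nu e^\phi=-\frac n2\log\det\nolimits_{\mathbb R^k}(1-m^{-4}K^2)=O(n/m^4).$$
Together with data processing and (7), this yields
$$nc/m^3-O(n/m^4)\le I(\hat G_A;\hat G_B)\le I(Z_A;Z_B)\le I(U;V)+O(n\kappa^2). \tag{10}$$

If $\Gamma(U,V)<0$, the lemma holds because $v_n\ge0$. Otherwise (7) gives $I(U;V)=O(n\kappa^2)$. Since $\kappa^2\le m^{-4}$, (10) then gives $c=O(1/m)$. Now (9) and Lemma 3 prove the claim. ∎

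Equation (6) and Lemmas 7 and 8 give the upper bound in Proposition 5.

## 6. The lower bound in Proposition 5

Let $P_A,P_B$ attain $v_n$. Alice draws a standard Gaussian vector $\zeta\in\mathbb R^{kn}$ and forms
$$X=[h(1-P_A)\zeta]=h(1-P_A)\zeta+e,\qquad |e_u|\le h^{-2}.$$
Her input is the diagonal state given by the law of the class of $X$ in $\mathbb G^n$. Bob does the same with $P_B$.

**The reference term.** Measuring $R_A$ and the shifted register in the standard basis reveals $N_A$. Hence $I(\bar U;\bar V)\ge I(N_A;N_B)$. Also $I(S_A;\bar U)\le I(S_A;G_A)$, and likewise for Bob. By (5),
$$\Gamma(\bar U,\bar V)\le n\Gamma_0+n\kappa^2/m. \tag{11}$$

**The form of the output.** On a diagonal input, the registers $a',s'$ produced in step 1 are independent of the rest of the output and of the noise, so we may ignore them. What remains of $U$ is classical. It consists of $T_A=(S_A^1,\dots,S_A^{m-1})$ and the class modulo $h^3$ of
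$$\tilde U=X+[G_A+\xi/h]=[Y_1+Y_2],$$
where $Y_1=G_A+h(1-P_A)\zeta$ and $Y_2=\xi/h+e$.

**The two outputs are nearly independent.** The Gaussian channel bound gives
$$I(\tilde U;G_A|P_AG_A)\le I(Y_1;G_A|P_AG_A)+I(Y_2;G_A\zeta)\le\frac{kn}{2h^2}+\frac{h^2}2\mathbb E|e|^2=O(n/h^2).$$
Given $G_A$, the variable $\tilde U$ is independent of the flags and of Bob's variables. The chain rule, applied on each side, therefore gives
$$I(U;V)\le I(P_AG_A,T_A\,;\,P_BG_B,T_B)+O(n/h^2).$$
The Gaussian vectors $P_AG_A$ and $P_BG_B$ are independent, because $P_AKP_B=0$. So the mutual information on the right is at most
$$I(T_A;G_B|P_AG_A)+I(T_B;G_A|P_BG_B).$$

To bound the first term, generate $G_B$ in two stages, using fresh standard Gaussian vectors $\xi',\xi''$:
$$G^\circ=\tfrac2mG_A+\sqrt{1-4/m^2}\;\xi',\qquad G_B=\tfrac12KG^\circ+(1-K^2/4)^{1/2}\xi''.$$
Condition on $P_AG_A$. Then $P_AG^\circ$ is independent noise, and $(1-P_A)G_A$ is still standard Gaussian on $\ker P_A$. By (T3)(ii) and (7),
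$$I(T_A;G_B|P_AG_A)\le I(T_A;(1-P_A)G^\circ|P_AG_A)\le\frac4{m^2}I(T_A;G_A)=O(n\kappa^2/m).$$
The second term is bounded in the same way. Since $h\ge m/\kappa$, we obtain
$$I(U;V)=O(n\kappa^2/m). \tag{12}$$

**The output predicts the withheld flag.** Let $\hat U$ be the representative of $\tilde U$ modulo $h^3$ with coordinates in $[-h^3/2,h^3/2)$. It is a function of $U$. Since $\mathbb E\tilde U_u^4=O(h^4)$,
$$\mathbb E|\hat U_u-\tilde U_u|^2\le4\,\mathbb E\big[\tilde U_u^2\,\mathbf 1_{|\tilde U_u|\ge h^3/2}\big]=O(h^{-2}).$$
Put $y=L_A^{1/2}P_A\hat U$. Because $P_AY_1=P_AG_A$, we have
$$\mathbb E|y-L_A^{1/2}P_AG_A|^2=O(n/h^2).$$

Let $\pi$ be the uniform law on signs. Apply (T4) conditionally on $U$, with $\phi=\kappa S_A\cdot y$, and use $\log\cosh z\le z^2/2$. This gives
$$I(S_A;U)+D(\operatorname{law}(S_A)\|\pi)\ge\kappa^2\,\mathbb E\big[f(G_A)\cdot y-\tfrac12|y|^2\big]=\frac{n\kappa^2}2\big(\tau(P_AL_A)+O(1/m)\big).$$

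In a single use, each coordinate of the flag has mean zero, and every product of two or more coordinates has mean $O(\kappa^2)$. By Parseval's identity, the $\chi^2$-divergence of the flag from uniform is $O(\kappa^4)$. So $D(\operatorname{law}(S_A)\|\pi)=O(n\kappa^4)$, and
$$I(S_A;U)\ge\frac{n\kappa^2}2\big(\tau(P_AL_A)-O(1/m)\big). \tag{13}$$

The same holds for Bob. Substituting (11)–(13) into (6) completes the proof of Proposition 5. ∎

## 7. Proofs of the main results

In each part of Theorem 1 it suffices to compute two distinct thresholds separating the halting and non-halting cases. Replacing a channel by its $t$-th tensor power multiplies each of the three capacities by $t$, so the gap can then be made larger than $\gamma$.

### Part (a)

Take the instance from Lemma 4. By (1) and Proposition 5,
$$Q_\Sigma(\mathcal N)=-\Gamma_0+\frac{\kappa^2}2\big(v+O(m^{-1/2})\big).$$
Choose $m$ so that the term $O(m^{-1/2})$ is below $(v_+-v_-)/4$ in absolute value. Since $\Gamma_0$ is computable, this gives rational thresholds with a positive gap.

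Now approximate the weights and the local channels in $\mathcal N$ by rational ones. Rational channels are dense among channels with real Choi matrix: mix slightly with the completely depolarizing channel, round, and correct the partial trace. By (T2) and (1), a computable accuracy preserves half of the gap. ∎

### Part (b)

We use teleportation to transfer Alice's rate to Bob. Let $\mathcal N:AB\to C$ be the channel from (a), with environment $E$. Let $d\ge|A|$ be a power of 2, and let $w\ge1$ be an integer.

Define $\mathcal N'$ as follows. Alice inputs $A'A$ and Bob inputs $BD_1\cdots D_w$, where each new register has dimension $d$. The channel picks $j\in\mathbb Z_w$ uniformly and measures $A'D_j$ in the qubit Bell basis, with outcome $\Omega$. It applies $\mathcal N$ to $AB$. It outputs $j$, $\Omega$, $C$ and the remaining registers $D'$. The Choi matrix is rational, and the complementary output is $j\Omega E$.

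Put $b=2\log(d|B|)$. We claim that
$$0\le Q_B(\mathcal N')-Q_\Sigma(\mathcal N)-(w-1)\log d\le b/w. \tag{14}$$

Consider $n$ uses, with a pure input for Alice and an input $\sigma$ for Bob. System labels now refer to the whole block. Write $\mathbf j\in\mathbb Z_w^n$ for the choices and $D_{\mathbf j}$ for the chosen registers. The coherent information is
$$I_c'=H(\Omega CD'|\mathbf j)-H(\Omega E|\mathbf j).$$

If $\sigma=\sigma_B\otimes\pi_D$, where $\pi$ denotes a maximally mixed state, then $\Omega D'$ is maximally mixed and independent of $CE$. In that case $I_c'=H(C)-H(E)+(w-1)n\log d$. Alice's pure input can have any marginal on $A$, so the lower bound in (14) follows.

For general $\sigma$, put
$$\Delta=wn\log d-H(D|B),\qquad \Delta_{\mathbf j}=n\log d-H(D_{\mathbf j}|B).$$
Thus $\Delta_{\mathbf j}$ is the relative entropy of $\sigma_{D_{\mathbf j}B}$ from $\pi\otimes\sigma_B$. For each fixed $\mathbf j$, data processing gives
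$$H(\Omega E)\ge2n\log d+H(E)-\Delta_{\mathbf j}.$$
The $w$ choices $\mathbf j+t(1,\dots,1)$, for $t\in\mathbb Z_w$, partition the registers of $D$. Subadditivity of conditional entropy therefore gives $\mathbb E_{\mathbf j}\Delta_{\mathbf j}\le\Delta/w$.

Next, the Araki–Lieb inequality gives
$$H(D')\le H(DB)+H(D_{\mathbf j}B)\le(w-1)n\log d-\Delta+nb.$$
We also have $H(D')\le(w-1)n\log d$ and $H(\Omega CD')\le2n\log d+H(C)+H(D')$. Combining these bounds,
$$I_c'\le H(C)-H(E)+(w-1)n\log d+\Delta/w-\max(\Delta-nb,0).$$
The last two terms total at most $nb/w$. The marginal input on $AB$ is a product, so $H(C)-H(E)\le F_n(\mathcal N)$. This proves (14).

Choosing $w$ large preserves a positive gap from (a). ∎

### Part (c)

We use dense coding, as in [17]. Take $\mathcal N$ from (a). The first two senders input $A'A$ and $B'B$, where $A',B'$ are qubit registers of dimensions at least $|A|,|B|$. The third sender's input is measured and selects a Pauli operator on $A'B'$. The channel applies that operator, applies $\mathcal N$ to $AB$, and outputs $A'B'C$.

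By the Holevo–Schumacher–Westmoreland theorem and the Holevo bound (see [18]), the third sender's largest rate is the regularized maximum of her Holevo information. The maximum is over her input distribution and over fixed block inputs of the other two senders.

For fixed inputs on $n$ uses, this Holevo information is at most
$$n\log|A'B'|+I_c(A'^nB'^n\rangle C^n),$$
with equality for uniformly random Pauli operators. By convexity, the last term is maximized by pure inputs, and its maximum is $F_n(\mathcal N)$. The largest rate is therefore $\log|A'B'|+Q_\Sigma(\mathcal N)$, and (a) applies. ∎

### Proof of Corollary 2

The numbers $F_n$ and $F_n^0$ are computable by searching finite nets, since entropy has an explicit modulus of continuity. By (1), the statements $Q_\Sigma>r$ and $Q_B>r$ are recursively enumerable. Theorem 1 gives hardness, which proves item 1.

An approximation of any of the three regions would approximate $Q_B$ within a fixed constant. This contradicts Theorem 1(b) for large $\gamma$, and proves item 2.

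A function as in item 3 would make $\max_{n\le n(\mathcal N)}F_n/n$ or $\max_{n\le n(\mathcal N)}F_n^0/n$ a computable approximation, within 2, of $Q_\Sigma$ or $Q_B$. This again contradicts Theorem 1.

Suppose item 4 fails for some $\gamma$. Then $\mathfrak M$ does not halt exactly when the algorithm lists a bound below $r+\gamma$ for the channel of Theorem 1. Non-halting would then be recursively enumerable, which is false. ∎
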